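\documentclass[12pt,a4paper,twoside]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{property}[theorem]{Property}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\X}{\mathcal{X}}

\begin{document}

\title{ORBITS OF CONTINUOUS VECTOR FIELDS AND THE RASHEVSKY--CHOW THEOREM}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:}
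We describe the orbits of a countable family of continuous vector fields with
unique integral lines. No derivatives and no commutator conditions are assumed.
Every orbit is an immersed rational homology manifold, and an open orbit carries,
at each of its points, coordinates of the second kind of nonzero degree. Hence
connectivity by integral lines survives uniformly small perturbations of the
fields. We deduce a Rashevsky--Chow theorem of arbitrary step for Lipschitz
vector fields, and the $C^1$-stability of accessibility for partially hyperbolic
diffeomorphisms with center of any dimension. The latter was proved by Didier
(2003) and by Avila and Viana (2020) for centers of dimension one and two.

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In 1938 Rashevsky, and a year later Chow, proved the theorem on which
Carnot--Carath\'eodory geometry rests.

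\begin{theorem}[\cite{Ra,Ch}]
If smooth vector fields on a connected manifold, together with their iterated
commutators, span every tangent space, then any two points can be joined by
finitely many segments of integral lines of these fields.
\end{theorem}

For an arbitrary family of fields, the set of points that can be joined to $x$
in this way is called the \emph{orbit} of $x$. Two classical results describe
orbits when nothing is assumed about commutators.

\begin{theorem}[\cite{Su1,St}] \label{Th:SS}
Every orbit of a family of smooth vector fields is an immersed submanifold.
\end{theorem}

\begin{theorem}[\cite{Su2,Gr}] \label{Th:SG}
If finitely many smooth vector fields on a closed manifold have a single orbit,
then so do all smooth fields that are uniformly close enough to them.
\end{theorem}

All three theorems are proved by differentiating the mappings
\begin{equation} \label{Eq:Second}
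 (t_1,\dots,t_k)\mapsto \exp(t_kX_{j_k})\circ\dots\circ\exp(t_1X_{j_1})(x)
\end{equation}
and choosing one of maximal rank. We call such mappings \emph{coordinates of the
second kind}, although they need not be injective.

It is natural to ask how much smoothness this theory really needs. Connectivity
theorems are known for Lipschitz fields in step two \cite{RS1}, and in higher
step for fields whose smoothness grows with the step \cite{BBP,FR}. Orbits of
involutive families of Lipschitz fields are treated in \cite{MM}. Nonsmooth
distributions also give rise to new geometries, for example of noninteger
dimension \cite{EL}. Our starting point is the following result, which
Basalaev and Vodopyanov obtained for their study of approximate
differentiability.

\begin{theorem}[\cite{BV}] \label{Th:BV}
In a connected equiregular Carnot--Carath\'eodory space with $C^1$-smooth basic
vector fields, any two points can be joined by finitely many segments of
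integral lines of the basic horizontal fields.
\end{theorem}

Their proof replaces rank by topological degree. They build a mapping
\eqref{Eq:Second} out of horizontal fields and compute its degree by comparison
with the nilpotent tangent cone.

We show that a mapping of nonzero degree exists whenever the orbit is open. No
tangent cone and no derivatives are required. A continuous vector field is called
\emph{uniquely integrable} if the Cauchy problem for it has unique solutions.
Multiplication by a positive function does not change orbits, so we take the
fields to be complete. An orbit carries the finest topology in which all
mappings \eqref{Eq:Second} are continuous.

\begin{theorem} \label{Th:Intro}
Let $\Or$ be an orbit of a finite or countable family of uniquely integrable
continuous vector fields on an $N$-dimensional manifold $\M$.

$1)$ Every point of $\Or$ has a neighborhood in $\Or$ that is embedded in $\M$
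as a locally closed set.

$2)$ $\Or$ is a rational homology manifold of some dimension $n\le N$, and $n=N$
exactly when $\Or$ is open. If $n\le 3$, then $\Or$ is a topological manifold.

$3)$ If $\Or$ is open, then for every $x\in\Or$ there are a mapping
\eqref{Eq:Second}, a compact cube $K\subset\R^k$ and a neighborhood of $x$ that
is covered by every continuous mapping of $K$ uniformly close enough to
\eqref{Eq:Second}.

$4)$ If the fields are locally Lipschitz, then $\Or$ is $n$-rectifiable, has
Hausdorff dimension $n$, and has finite $n$-dimensional Hausdorff measure locally
in the orbit topology.
\end{theorem}

In particular, either the fields join any two points of a connected manifold, or
some orbit is a homology manifold of lower dimension. Theorem~\ref{Th:SG} extends
in full.

\begin{theorem} \label{Th:Stable}
Let uniquely integrable continuous vector fields $X_1,\dots,X_m$ on a closed
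Riemannian manifold have a single orbit. Then there are $\varepsilon>0$ and
$L\in\mathbb N$ with the following property. For any continuous vector fields
$Y_1,\dots,Y_m$ with $|Y_j-X_j|<\varepsilon$, any two points can be joined by at
most $L$ segments of integral lines of $Y_1,\dots,Y_m$.
\end{theorem}

Unique integrability of the $X_j$ cannot be omitted (Remark~\ref{Rem:Sharp}).
From Theorem~\ref{Th:Intro} we also derive a Rashevsky--Chow theorem for
Lipschitz fields, of arbitrary step and without equiregularity
(Theorem~\ref{Th:Chow}). It contains Theorem~\ref{Th:BV}.

Horizontal distributions that are merely continuous occur naturally in dynamics.
A partially hyperbolic diffeomorphism is called \emph{accessible} if any two
points can be joined by a path along its stable and unstable leaves. Whether
accessibility persists under perturbation is a basic question in the work of Pugh
and Shub on stable ergodicity \cite{PS}; see the survey \cite{W}. Stably accessible
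diffeomorphisms are $C^1$-dense \cite{DW}. That accessibility itself is stable was
proved by Didier \cite{D} for one-dimensional center and by Avila and Viana
\cite{AV} for two-dimensional center. To our knowledge the general case has
remained open.

\begin{theorem} \label{Th:Access}
Accessibility is a $C^1$-open property of partially hyperbolic diffeomorphisms of
a closed manifold, for every dimension of the center bundle.
\end{theorem}

Accessibility classes are conjectured to be manifolds \cite{W}. For dynamically
coherent systems with two-dimensional center this is proved in \cite{RH,RV}.
Theorem~\ref{Th:Classes} shows that they are always rational homology manifolds.
It also shows that they are topological manifolds for coherent systems with
$C^1$ holonomies or with center of dimension at most three.

The main difficulty is that a continuous mapping can cover an open set in the
manner of a Peano curve, with no degree at all. We therefore treat all the mappings
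\eqref{Eq:Second} at once, as one mapping $\pi$ of an infinite-dimensional space.
The local homology of this space along the fibers of $\pi$ forms sheaves to which
the flows lift. A nonzero section has invariant support, which gives local
compactness of the orbit. The same section bounds the monodromy of every sheaf to
which the flows lift, and the remaining assertions follow from this bound.

Several ideas are borrowed. The passage from locally constant homology sheaves to
homology manifolds is due to Bredon \cite[Ch.~V]{Br} and was applied to
homogeneous spaces by Bryant \cite{Bry}. The way we view $\pi$ is close to the
homology fibrations of McDuff and Segal \cite{MS}. For subgroups of Lie groups,
the model for Theorem~\ref{Th:Intro} is Yamabe's theorem \cite{Y}. The proof of
Theorem~\ref{Th:Chow} uses Bony's argument with exterior normals \cite{Bo}.

\section{Geometry of orbits}

The paper has four sections. This one fixes the notation and the elementary
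properties of orbits. Section~\ref{S2} recalls the sheaf theory that we need and
constructs the sheaves of local homology. Section~\ref{S3} proves the theorem on
orbits for arbitrary continuous flows. Section~\ref{S4} contains the
applications.

\subsection{Flows and the coordinates of the 2nd kind}

A \emph{flow} on a topological space is a continuous action of $\R$. A complete
uniquely integrable continuous vector field generates a flow, by uniqueness and
the Arzel\`a--Ascoli theorem.

Fix a nonempty, at most countable set $J$, and a sequence $j_1,j_2,\dots$ in which
every element of $J$ occurs infinitely often. A \emph{$J$-space} is a topological
space $X$ with flows $\varphi^j$, $j\in J$. A mapping of $J$-spaces is
\emph{equivariant} if it commutes with the flows.

Let $W=\bigcup_k\R^k$ be the space of finitely supported sequences, with the
inductive limit topology and the standard basis $e_1,e_2,\dots$. Every compact
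subset of $W$ lies in some $\R^k$. For $t\in\R^k$ and $x\in X$ put
$$
 \Phi_t=\varphi^{j_k}_{t_k}\circ\dots\circ\varphi^{j_1}_{t_1},\qquad
 \pi_x(t)=\Phi_t(x).
$$
The mapping $\pi_x:W\to X$ is continuous, and
\begin{equation} \label{Eq:Append}
 \pi_x(t+se_l)=\varphi^j_s(\pi_x(t))\qquad\text{if } t\in\R^k,\ l>k,\ j_l=j .
\end{equation}
Thus the orbit of $x$ is $\pi_x(W)$.

A \emph{guided path} in $X$ is a path $\lambda\mapsto\Phi_{t(\lambda)}(y)$, where
$y\in X$ and $t(\cdot)$ is a continuous path in some $\R^k$. Guided paths lift
under an equivariant mapping $p:E\to X$. Indeed, if $p(e)=\Phi_{t(0)}(y)$, then
$\lambda\mapsto\Phi_{t(\lambda)}\Phi_{t(0)}^{-1}(e)$ is a guided lift that starts
at $e$.

\subsection{The orbit topology}

From now on $\M$ is a second countable topological $N$-manifold without boundary,
equipped with a metric and with the structure of a $J$-space. Fix $x\in\M$ and put
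$\pi=\pi_x$, $\Or=\pi(W)$. A set $A\subset\Or$ is open in the \emph{orbit
topology} if $\pi^{-1}(A)$ is open in $W$.

\begin{property} \label{Pr:Top}
$(1)$ The inclusion $\Or\to\M$ is continuous. The space $\Or$ is Hausdorff,
connected and $\sigma$-compact. For compact $K\subset W$, the topologies of $\Or$
and $\M$ agree on $\pi(K)$.

$(2)$ $\Or$ is a $J$-space, and its topology does not depend on the choice of $x$
in $\Or$.

$(3)$ $\Or$ is locally connected. Any two points of a connected open set
$V\subset\Or$ are joined in $V$ by a finite chain of guided paths.

$(4)$ If $\Or$ has an interior point in $\M$, then it is open in $\M$ and the two
topologies on it agree.
\end{property}

\begin{proof}
Item (1) is immediate, since a continuous injection of a compact space into a
Hausdorff space is an embedding.

The mapping $\bigsqcup_k\R^k\to\Or$ is a quotient mapping. Hence so is its product
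with the identity of the locally compact space $\R$. Now \eqref{Eq:Append} shows
that the flows are continuous on $\R\times\Or$. Therefore $\pi_y:W\to\Or$ is
continuous for every $y\in\Or$, and (2) follows by symmetry.

For (3), let $V\subset\Or$ be open. Call two points equivalent if they are joined
in $V$ by a chain of guided paths. The preimage of a class in $\R^k$ is a union of
components of the open set $\R^k\cap\pi^{-1}(V)$. So the classes are open and path
connected, and hence they are the components of $V$.

Under the hypothesis of (4), Baire's theorem gives a compact $K$ such that
$\pi(K)$ contains a nonempty open subset of $\M$. This subset is open in $\Or$, and
by (1) the two topologies agree on it. Its images under the homeomorphisms $\Phi_t$
cover $\Or$.
\end{proof}

A \emph{plaque} is an open subset $S$ of $\Or$ that is closed in some open set
$\Omega\subset\M$ and on which the two topologies agree. A guided path in $\Omega$
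that meets $S$ lies in $S$, since the times it spends in $S$ form an open and
closed set.

\section{Sheaves and local homology} \label{S2}

All homology and cohomology groups have rational coefficients. All sheaves are
sheaves of $\Q$-vector spaces.

\subsection{Dimension and spectral sequences} \label{S21}

We recall some standard facts from \cite{Br}. Let $X$ be a locally compact
Hausdorff space. Its \emph{dimension} $\dim X$ is the supremum of those $p$ for
which $H^p_c(V)\neq0$ for some open $V\subset X$. Then $H^p_c(V;\F)=0$ for all
$p>\dim X$ and all sheaves $\F$. The dimension is a local invariant. It does not
increase on passing to a locally closed subset, and for separable metric spaces it
is at most the covering dimension \cite[II.16]{Br}. The functors $H^p_c$ commute
with directed limits of sheaves \cite[II.14]{Br}.

Let $\dim X<\infty$. Let $\mathcal C_*$ be a chain complex of $c$-soft sheaves on
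$X$, with homology sheaves $\F_q$. For open $V\subset X$ there is a natural
convergent spectral sequence \cite[IV.2]{Br}
\begin{equation} \label{Eq:SS}
 H^p_c(V;\F_q)\ \Longrightarrow\ H_{q-p}\bigl(\Gamma_c(V;\mathcal C_*)\bigr),
\end{equation}
whose differentials go from $(p,q)$ to $(p+r,q+r-1)$, $r\ge2$. We use it in two
cases.

\emph{Borel--Moore chains} \cite[V.3, V.5, V.8]{Br}. Here the homology sheaf
$\LL_q$ is generated by the presheaf $V\mapsto H^q_c(V)^*$, and
\begin{equation} \label{Eq:BM}
 H^p_c(V;\LL_q)\ \Longrightarrow\ H^c_{q-p}(V),\qquad
 H^c_i(V)=\varinjlim_{K\subset V\text{ compact}}H^i(K)^* .
\end{equation}
We have $H^c_i(V)=0$ for $i<0$. If $V$ is connected and locally connected, then
$H^c_0(V)=\Q$, because every compact subset lies in a continuum in $V$.

The space $X$ is a \emph{rational homology $n$-manifold} if $\LL_q=0$ for $q\ne n$
and $\LL_n$ is locally constant with stalk $\Q$. If $Y\times\R$ is such a space,
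then $Y$ is a rational homology $(n-1)$-manifold, since
$H^q_c(V\times I)=H^{q-1}_c(V)$ for open intervals $I$. By Wilder's theorem, a
second countable rational homology $n$-manifold with $n\le2$ is a topological
manifold \cite[V.16]{Br}.

\emph{Singular chains of a space over $X$.} Let $\rho:Y\to X$ be a continuous
mapping into a Hausdorff space. Denote by $\HH_q(\rho)$ the sheaf on $X$ generated
by the presheaf of singular homology groups
$V\mapsto H_q(Y,Y\setminus\rho^{-1}V)$. The carrier $|c|$ of a singular chain $c$
is compact, so the stalks are
\begin{equation} \label{Eq:Stalk}
 \HH_q(\rho)_y=H_q\bigl(Y,Y\setminus\rho^{-1}(y)\bigr).
\end{equation}
Suppose again that $X$ is locally compact and of finite dimension. Let
$\mathfrak S_*(V)$ be the direct limit of the singular complex of $\rho^{-1}V$
under iterated barycentric subdivision. It has the homology of $\rho^{-1}V$. Each
$\mathfrak S_q$ is a flabby cosheaf on $X$, being the direct image of the singular
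cosheaf of $Y$. Hence $\mathfrak S_q(V)=\Gamma_c(V;\mathcal C_q)$ for $c$-soft
sheaves $\mathcal C_q$ \cite[V.1]{Br}. The stalk of $\mathcal C_*$ at $y$ is
$\mathfrak S_*(X)/\mathfrak S_*(X\setminus\{y\})$, so the homology sheaves are the
$\HH_q(\rho)$. Thus \eqref{Eq:SS} becomes
\begin{equation} \label{Eq:Sing}
 H^p_c\bigl(V;\HH_q(\rho)\bigr)\ \Longrightarrow\ H_{q-p}(\rho^{-1}V).
\end{equation}
This spectral sequence is natural with respect to mappings of spaces over $X$.

\subsection{Equivariant sheaves}

A sheaf $\F$ on a $J$-space $X$ is \emph{equivariant} if its \'etale space is a
$J$-space, the projection to $X$ is equivariant, and the flows are linear on
stalks.

\begin{lemma} \label{L:Parallel}
Let $\beta$ be a section of an equivariant sheaf over an open set $V$. Along a
guided path in $V$, the section vanishes either everywhere or nowhere.
\end{lemma}

\begin{proof}
Let the path be $\Phi_{t(\lambda)}(y)$. Then
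$\lambda\mapsto\Phi_{t(\lambda)}^{-1}\beta(\Phi_{t(\lambda)}(y))$ is a continuous
path in the stalk at $y$. The stalk is discrete, so this path is constant.
\end{proof}

By Property~\ref{Pr:Top}(3), two sections of an equivariant sheaf on $\Or$ that
agree at one point of a connected open set agree on all of it. Consequently,
\emph{the \'etale space of an equivariant sheaf on $\Or$ is Hausdorff}.

\begin{lemma} \label{L:Criterion}
Let $h$ be a presheaf on a $J$-space. Suppose that for each of the flows
$\varphi$ we are given isomorphisms $\tau_s:h(V)\to h(\varphi_sV)$ that commute
with restrictions and satisfy $\tau_{s+s'}=\tau_s\tau_{s'}$. Suppose also that for
$\alpha\in h(V)$
\begin{equation} \label{Eq:Local}
 (\tau_s\alpha)|_{V'}=\alpha|_{V'}\quad\text{whenever }
 \varphi_{-\sigma}V'\subset V\text{ for all $\sigma$ between $0$ and $s$}.
\end{equation}
Then the sheaf generated by $h$ is equivariant.
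\end{lemma}

\begin{proof}
The $\tau_s$ induce an action of $\R$ by homeomorphisms of the \'etale space. It
remains to check joint continuity, and by the group law it suffices to do this at
$s=0$. Let $\alpha\in h(V)$ and $y\in V$. Choose a neighborhood $V'$ of $y$ with
$\varphi_{-\sigma}V'\subset V$ for all small $\sigma$. For $(s,z)$ close to
$(0,y)$ we have $\varphi_sz\in V'$. So \eqref{Eq:Local} gives
$\tau_s(\alpha_z)=\alpha_{\varphi_sz}$, and the right-hand side is continuous in
$(s,z)$.
\end{proof}

\begin{corollary} \label{C:BM}
On a locally compact Hausdorff $J$-space the sheaves $\LL_q$ are equivariant.
\end{corollary}

\begin{proof}
Let $\tau_s$ be dual to $\varphi_s^*:H^q_c(\varphi_sV)\to H^q_c(V)$. In the
situation of \eqref{Eq:Local}, consider the mappings $V^+\to(V')^+$ of one-point
compactifications that send $y$ to $\varphi_\sigma y$ if this point lies in $V'$,
and to infinity otherwise. They form a homotopy as $\sigma$ runs from $0$ to $s$.
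So they all induce the same mapping $H^q_c(V')\to H^q_c(V)$, and this is
\eqref{Eq:Local}.
\end{proof}

\subsection{Local homology of the coordinates of the 2nd kind}

The next lemma is the reason for using infinitely many coordinates.

\begin{lemma} \label{L:Equiv}
Let $X$ be a Hausdorff $J$-space and $z\in X$. Then the sheaves $\HH_q(\pi_z)$ are
equivariant.
\end{lemma}

\begin{proof}
Fix $j\in J$ and write $\varphi=\varphi^j$. Every class
$\alpha\in H_q(W,W\setminus\pi_z^{-1}V)$ comes from a pair
$(\R^k,\R^k\setminus\pi_z^{-1}V)$. Any two such representatives become equal for a
larger $k$. Choose $l>k$ with $j_l=j$. By \eqref{Eq:Append}, the mapping
$t\mapsto t+se_l$ sends this pair into $(W,W\setminus\pi_z^{-1}(\varphi_sV))$. Let
$\tau_s\alpha$ be the image of the representative.

If $l'>l$ and $j_{l'}=j$, then $\pi_z$ is constant along the homotopy
$$
 t\mapsto t+\bigl(s+(1-\lambda)s'\bigr)e_l+\lambda s'e_{l'},\qquad 0\le\lambda\le1,
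 \quad t\in\R^k.
$$
Taking $s=0$ shows that $\tau_{s'}\alpha$ does not depend on $l$. Hence it does not
depend on the representative either. For general $s$ the homotopy gives
$\tau_{s'}\tau_s=\tau_{s+s'}$. Since $\tau_0$ is the identity, every $\tau_s$ is an
isomorphism. It clearly commutes with restrictions.

In the situation of \eqref{Eq:Local}, if $\pi_z(t)\notin V$, then
$\pi_z(t+\sigma e_l)\notin V'$ for all $\sigma$ between $0$ and $s$. So
$t\mapsto t+\sigma e_l$ is a homotopy of mappings of pairs into
$(W,W\setminus\pi_z^{-1}V')$. This proves \eqref{Eq:Local}, and
Lemma~\ref{L:Criterion} applies.
\end{proof}

A singular $q$-chain $c$ in $W$ defines a section of $\HH_q(\pi_z)$ over the open
set $\Omega_z(c)=X\setminus\pi_z(|\partial c|)$. By \eqref{Eq:Stalk}, the support
of this section is
$$
 S_z(c)=\bigl\{y\in\Omega_z(c): c\ne0\text{ in }
 H_q\bigl(W,W\setminus\pi_z^{-1}(y)\bigr)\bigr\}.
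$$

\begin{corollary} \label{C:Support}
The set $S_z(c)$ is closed in $\Omega_z(c)$ and is contained in the compact set
$\pi_z(|c|)$. A guided path in $\Omega_z(c)$ that meets $S_z(c)$ lies in $S_z(c)$.
\end{corollary}

\begin{proof}
The support of a section is closed. If $y\notin\pi_z(|c|)$, then $c$ is a chain in
$W\setminus\pi_z^{-1}(y)$, so its class is zero. The last assertion follows from
Lemmas~\ref{L:Parallel} and~\ref{L:Equiv}.
\end{proof}

\section{Theorem on orbits} \label{S3}

We can now state the main result for flows. It contains Theorem~\ref{Th:Intro}.

\begin{theorem} \label{Th:Main}
Let $\Or$ be the orbit of a point $x$ under an at most countable family of
continuous flows on a topological $N$-manifold $\M$.

$1)$ Every point of $\Or$ lies in a plaque. In particular, $\Or$ is locally
compact and second countable.

$2)$ $\Or$ is a rational homology manifold of dimension $n\le N$, and $n=N$ exactly
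when $\Or$ is open. If $n\le3$, then $\Or$ is a topological manifold.

$3)$ If $\Or$ is open, then there is a singular $N$-chain $c$ in some $\R^k$ such
that $x\notin\pi(|\partial c|)$ and $\pi_*c\ne0$ in $H_N(\M,\M\setminus\{x\})$.
Moreover, there are a compact cube $K\subset\R^k$, a number $\varepsilon>0$ and a
neighborhood $B$ of $x$ such that $F(K)\supset B$ for every continuous
$F:K\to\M$ with $\sup_K\dist(F,\pi)<\varepsilon$.

$4)$ If $\M$ is smooth and the flows are generated by locally Lipschitz vector
fields, then every point of $\Or$ lies in a plaque covered by finitely many
Lipschitz images of an $n$-simplex. The Hausdorff dimension of $\Or$ is $n$.
\end{theorem}

The two main steps are Lemmas~\ref{L:Plaque} and~\ref{L:Monodromy}. The proof is
completed in Subsection~\ref{S33}.

\subsection{Local compactness}

\begin{lemma} \label{L:Plaque}
There is a chain $c$ in $W$ with $x\in S_x(c)$. For every such chain, the set
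$S_x(c)\subset\M$ is a plaque.
\end{lemma}

\begin{proof}
Apply \eqref{Eq:Sing} to $\pi:W\to\M$ with $V=\M$. Since $H_0(W)\ne0$, some sheaf
$\HH_q(\pi)$ has a nonzero stalk. By \eqref{Eq:Stalk} the stalks vanish outside
$\Or$. By Lemma~\ref{L:Equiv} the stalks at all points of $\Or$ are isomorphic. So
$H_q(W,W\setminus\pi^{-1}(x))\ne0$, and any chain representing a nonzero class
satisfies $x\in S_x(c)$.

Write $S=S_x(c)$ and $\Omega=\Omega_x(c)$, and use Corollary~\ref{C:Support}. The
set $S$ is closed in $\Omega$. It lies in $\pi(|c|)$, so it is a subset of $\Or$ on
which the two topologies agree. For each $k$, the set $\R^k\cap\pi^{-1}(S)$ is a
union of components of the open set $\R^k\cap\pi^{-1}(\Omega)$, because $\pi$ maps
paths in $\R^k$ to guided paths. Hence $S$ is open in $\Or$.
\end{proof}

The homeomorphisms $\Phi_t$ take plaques to plaques, so every point of $\Or$ lies
in a plaque. A $\sigma$-compact orbit is covered by countably many of them. This
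proves item~1) of Theorem~\ref{Th:Main}.

Put $n=\dim\Or$; then $n\le N$. Since dimension is local and $\Or$ is homogeneous,
every nonempty open subset of $\Or$ has dimension $n$. Cohomology with compact
supports is the direct sum over components. Therefore
\begin{equation} \label{Eq:Top}
 \text{every nonempty open set in $\Or$ contains a connected open $V$ with }
 H^n_c(V)\neq0 .
\end{equation}

\subsection{Finiteness of the local monodromy}

Each germ of a sheaf extends to some neighborhood, but that neighborhood depends
on the germ. The chain $c$ of Lemma~\ref{L:Plaque} gives a uniform bound.

\begin{lemma} \label{L:Monodromy}
The point $x$ has a connected open neighborhood $U$ in $\Or$ with the following
property. Let $E$ be a Hausdorff $J$-space and let $p:E\to\Or$ be an equivariant
local homeomorphism. Then every component of $p^{-1}(U)$ is a finite covering of
$U$.
\end{lemma}

\begin{proof}
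Fix a $q$-chain $c$ with $x\in S_x(c)$. Let $U_0$ be the component of $x$ in the
plaque $S_x(c)$. It is open in $\Or$ and disjoint from $\pi(|\partial c|)$. The set
$T=|c|\cap\pi^{-1}(x)$ is compact, and $\Phi_t(x)=x$ for $t\in T$. Hence there is a
connected open neighborhood $U$ of $x$ such that
\begin{equation} \label{Eq:U}
 \Phi_t(U)\subset U_0\qquad\text{for all }t\in T .
\end{equation}

Every component of $p^{-1}(U)$ meets $p^{-1}(x)$, since chains of guided paths in
$U$ can be lifted. So it suffices to fix $e\in p^{-1}(x)$ and study the component
of $e$. We have $p\circ\pi_e=\pi$, and hence $p^{-1}(U_0)\subset\Omega_e(c)$.

\textsc{1st step.} We claim that $S_e(c)$ meets $p^{-1}(x)$.

Suppose it does not. The fiber $p^{-1}(x)$ is closed and discrete, so it meets any
compact subset of $E$ in a finite set. Choose a compact cube $K'\subset W$
containing $|c|$, so large that
$$
 c=0\quad\text{in }H_q\bigl(K',K'\setminus\pi_e^{-1}(e')\bigr)
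$$
for each of the finitely many points $e'\in p^{-1}(x)\cap\pi_e(|c|)$. For all other
$e'\in p^{-1}(x)$ the same equality is trivially true.

The set $K'\cap\pi^{-1}(x)$ is the union of the disjoint closed sets
$K'\cap\pi_e^{-1}(e')$, and only finitely many of them are nonempty. By the
Mayer--Vietoris sequence,
$$
 H_q\bigl(K',K'\setminus\pi^{-1}(x)\bigr)
 =\bigoplus_{e'\in p^{-1}(x)}H_q\bigl(K',K'\setminus\pi_e^{-1}(e')\bigr).
$$
Hence $c=0$ in the group on the left. This contradicts $x\in S_x(c)$.

\textsc{2nd step.} Take $e'\in S_e(c)\cap p^{-1}(x)$, and let $C$ be its component
in $p^{-1}(U_0)$. We show that $C$ is a finite covering of $U_0$.

Every point of $E$ has arbitrarily small neighborhoods that $p$ maps
homeomorphically onto connected open subsets of $\Or$. Guided paths lift to guided
paths, and lifts are unique because $E$ is Hausdorff. By Property~\ref{Pr:Top}(3),
any two points of such a neighborhood are therefore joined inside it by a chain of
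guided paths. The same then holds for the connected open set $C$.

Corollary~\ref{C:Support} now gives $C\subset S_e(c)\subset\pi_e(|c|)$. Thus $C$ is
closed in $p^{-1}(U_0)$ and lies in a compact subset of $E$. So $p:C\to U_0$ is a
proper local homeomorphism of connected locally compact Hausdorff spaces, that is,
a finite covering.

\textsc{3rd step.} We have $e'=\Phi_t(e)$ for some $t\in|c|$. Since
$\pi(t)=p(e')=x$, this $t$ lies in $T$. The set $\Phi_t^{-1}(C)$ is the component of
$e$ in $p^{-1}(\Phi_t^{-1}U_0)$, and it is a finite covering of $\Phi_t^{-1}U_0$. By
\eqref{Eq:U} the latter set contains $U$. The component of $e$ in $p^{-1}(U)$ is a
component of the restriction of this covering to $U$. So it is a finite covering
of $U$.
\end{proof}

\begin{corollary} \label{C:Sheaves}
Let $\F$ be an equivariant sheaf on $\Or$, and let $V\subset U$ be a connected open
set.

$(1)$ If $V$ is homeomorphic to a Euclidean space, then $\F|_V$ is constant.

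$(2)$ If $\beta_1,\dots,\beta_r$ are linearly independent sections of $\F$ over
$V$, then the induced mapping $H^n_c(V)^r\to H^n_c(V;\F)$ is injective.
\end{corollary}

\begin{proof}
Lemma~\ref{L:Monodromy} applies to the \'etale space of $\F$. So all its components
over $V$ are finite coverings of $V$. In case (1) these coverings are trivial, and
every germ extends uniquely to $V$.

For (2), write $\F|_V$ as the directed union of the subsheaves $\F'$ generated by
finitely many of these components, among them the images of the $\beta_i$. Given
$\F'$, choose a connected finite covering $\kappa:V'\to V$ over which all the
generating components become trivial. Then $\kappa^*\F'$ is generated by finitely
many global sections. Its \'etale space is Hausdorff, so a linear relation between
these sections that holds at one point holds everywhere. Hence $\kappa^*\F'$ is
constant.

Choose a morphism from $\kappa^*\F'$ to the constant sheaf $\Q^r$ that takes the
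sections $\kappa^*\beta_i$ to the standard basis. Averaging it over the fibers of
$\kappa$ gives a morphism $\F'\to\Q^r$ on $V$. This morphism is a left inverse of
the inclusion defined by the $\beta_i$. So $H^n_c(V)^r\to H^n_c(V;\F')$ is
injective for every $\F'$, and we pass to the direct limit.
\end{proof}

\subsection{Proof of the theorem on orbits} \label{S33}

\begin{proof}[Proof of Theorem~\ref{Th:Main}]
Item 1) was proved above.

\textsc{1st step: the orbit is a homology manifold.}
The sheaves $\LL_q$ on $\Or$ are equivariant by Corollary~\ref{C:BM}, and they
vanish for $q>n$. Suppose that the stalk of $\LL_q$ at $x$ contains $r$ independent
germs. Extend them to a connected open neighborhood of $x$ in $U$. By
Lemma~\ref{L:Parallel} they stay independent at every point of it. By
\eqref{Eq:Top} and Corollary~\ref{C:Sheaves}(2), there is then a connected open
set $V$ with
\begin{equation} \label{Eq:Rank}
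 \dim_\Q H^n_c(V;\LL_q)\ge r .
\end{equation}

Since $H^c_0(\Or)\ne0$, the sheaves $\LL_q$ are not all zero, by \eqref{Eq:BM}. Let
$s\le n$ be the least index with $\LL_s\neq0$. Choose $V$ as in \eqref{Eq:Rank},
with $q=s$ and $r=1$. In \eqref{Eq:BM} the term $H^n_c(V;\LL_s)$ survives. Indeed,
differentials leaving it land in degrees $p>n$, and differentials entering it start
from indices $q<s$. Hence $H^c_{s-n}(V)\ne0$, which forces $s=n$.

Thus $\LL_n$ is the only nonzero sheaf. Therefore $H^n_c(V;\LL_n)=H^c_0(V)=\Q$ for
every connected open $V$. By \eqref{Eq:Rank} the stalks of $\LL_n$ are
one-dimensional. A nonzero germ extends to a nowhere vanishing section on a
connected neighborhood, so $\LL_n$ is locally constant.

\textsc{2nd step: the rest of item 2).}
If $\Or$ is open, then $n=N$ by Property~\ref{Pr:Top}(4). Conversely, let $n=N$. By
\eqref{Eq:Top} there is a plaque $S$, closed in an open subset $\Omega$ of a chart,
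with $H^N_c(S)\neq0$. By duality $H_0(\Omega,\Omega\setminus S)\ne0$. So $S$
contains a component of $\Omega$, and $\Or$ is open.

Let $n\le3$, and suppose that $\Or$ is not a point. Then some flow has a
nonstationary point in the locally compact metrizable space $\Or$. Such a point has
a local cross-section \cite[Ch.~V, \S2]{NS}, that is, a neighborhood homeomorphic
to a product $Y\times\R$. By Subsection~\ref{S21}, $Y$ is a rational homology
manifold of dimension at most two, and hence a topological manifold. By
homogeneity, so is $\Or$.

\textsc{3rd step: item 3).}
Let $\Or$ be open, and let $V\subset U$ be an open coordinate ball around $x$. By
Lemma~\ref{L:Equiv} and Corollary~\ref{C:Sheaves}(1), all the sheaves $\HH_q(\pi)$
are constant on $V$. So are the sheaves $\HH_q(\mathrm{id}_\M)$. In both spectral
sequences \eqref{Eq:Sing} only the column $p=N$ is nonzero. By naturality we
obtain a commutative diagram with horizontal isomorphisms:
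$$
\begin{array}{ccc}
 H^N_c(V)\otimes H_N\bigl(W,W\setminus\pi^{-1}(x)\bigr)&\cong&H_0(\pi^{-1}V)\\[2pt]
 \big\downarrow{\scriptstyle 1\otimes\pi_*}&&\big\downarrow{\scriptstyle\pi_*}\\[2pt]
 H^N_c(V)\otimes H_N\bigl(\M,\M\setminus\{x\}\bigr)&\cong&H_0(V).
\end{array}
$$
The right vertical arrow is nonzero because $\pi^{-1}V\ne\emptyset$. Hence the left
one is nonzero, which gives the required chain $c$.

Let $K\subset\R^k$ be a compact cube containing $|c|$. Let $B$ be a small closed
coordinate ball centered at $x$ and disjoint from $\pi(|\partial c|)$. The manifold
$\M$ is an absolute neighborhood retract. So, if $\varepsilon$ is small, every
$F:K\to\M$ that is $\varepsilon$-close to $\pi$ is homotopic to $\pi|_K$ through
mappings that keep $|\partial c|$ outside $B$. Then $F_*c=\pi_*c$ in
$H_N(\M,\M\setminus B)$. This group maps isomorphically onto
$H_N(\M,\M\setminus\{y\})$ for every $y\in B$. Hence $F_*c$ is nonzero in each of
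these groups, and $B\subset F(|c|)$.

\textsc{4th step: item 4).}
Apply \eqref{Eq:Sing} to $\pi:W\to\Or$ with $V=\Or$. Since $H_0(W)\neq0$, we have
$H^q_c(\Or;\HH_q(\pi))\neq0$ for some $q\le n$. By equivariance,
$H_q(W,W\setminus\pi^{-1}(x))\neq0$. The sets $\R^k\setminus\pi^{-1}(x)$ are open in
$\R^k$, so a nonzero class is represented by a chain $c$ of affine $q$-simplices.
The mapping $\pi$ is locally Lipschitz on $\R^k$. By Lemma~\ref{L:Plaque}, the
plaque $S_x(c)$ is therefore covered by finitely many Lipschitz images of a
$q$-simplex. Its Hausdorff dimension is at most $q\le n$. It is also at least the
covering dimension, which is at least $n$. So $q=n$. The point $x\in\Or$ was
arbitrary, and countably many plaques cover $\Or$.
\end{proof}

\begin{remark}
Even for Lipschitz fields the orbits need not be $C^1$-smooth. Let $a,b\geq0$ be
nonzero smooth functions supported in $(0,1)$ and $(-1,0)$ respectively. For the
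fields $\partial_1+a(x_1)|x_2|\partial_3$ and $b(x_1)\partial_2$ in $\R^3$, the orbit
of the origin is the surface $x_3=|x_2|\int_0^{x_1}a$. We do not know whether orbits
of dimension $4\le n<N$ are always topological manifolds.
\end{remark}

\section{Applications: connectivity and accessibility} \label{S4}

\subsection{Stability of connectivity}

\begin{corollary} \label{C:Stable}
Let finitely many flows on a closed manifold $\M$ have a single orbit. Then there
are $L$ and $T$ with the following property. For all flows that are uniformly close
enough to the given ones on $[-1,1]\times\M$, any two points can be joined by at
most $L$ segments of trajectories, each of duration at most $T$.
\end{corollary}

\begin{proof}
For each $x$ take $K_x\subset\R^{k_x}$, $\varepsilon_x$ and $B_x$ from item~3) of
Theorem~\ref{Th:Main}. The interiors of finitely many of the sets $B_x$ cover $\M$.
Suppose the new flows are close enough to the given ones. Then, for each of these
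finitely many $x$, the new coordinates of the second kind are $\varepsilon_x$-close
to $\pi_x$ on $K_x$, and so they cover $B_x$. Hence any two points of $B_x$ are
joined through $x$ by $2k_x$ segments of new trajectories, with bounded durations.
Since $\M$ is connected, we obtain $L$ and $T$ by chaining the sets $B_x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Stable}]
Suppose that smooth fields converge uniformly to $X_j$. Their flows then converge
to the flow of $X_j$ uniformly on $[-1,1]\times\M$, by the Arzel\`a--Ascoli theorem
and unique integrability. So Corollary~\ref{C:Stable} gives $\varepsilon$, $L$ and
$T$ that serve all smooth fields $Y_j$ with $|Y_j-X_j|<\varepsilon$.

Now let the $Y_j$ be continuous. Approximate them uniformly by smooth fields
satisfying the same inequality. Join the two given points by at most $L$ segments
for each approximation. Along a subsequence the indices of the fields are constant
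and the segments converge uniformly. The limits are integral lines of the $Y_j$.
\end{proof}

\begin{remark} \label{Rem:Sharp}
On the torus $\R^2/2\pi\mathbb Z^2$ consider the single field
$\partial_1+|\sin x_2|^{1/2}\partial_2$. The circles $x_2=0$ and $x_2=\pi$ are
integral lines, and every other point lies on an integral line that connects them.
So any two points are joined by integral lines. A single smooth field never has
this property. Thus Theorem~\ref{Th:Stable} fails without unique integrability.
\end{remark}

\subsection{Rashevsky--Chow theorem for Lipschitz vector fields}

Let $Y,Z$ be locally Lipschitz vector fields. Following Rampazzo and Sussmann, let
$[Y,Z](y)$ be the convex hull of all limits of the usual commutator along sequences
of points of differentiability tending to $y$. This is a nonempty compact convex
set, and $[Z,Y](y)=-[Y,Z](y)$. In local coordinates the curve
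$$
 \gamma(s)=\exp(-sZ)\circ\exp(-sY)\circ\exp(sZ)\circ\exp(sY)(y)
$$
satisfies the following relation \cite{RS2}:
\begin{equation} \label{Eq:Comm}
 \dist\bigl(s^{-2}(\gamma(s)-y),\,[Y,Z](y)\bigr)\to0\qquad\text{as }s\to0 .
\end{equation}

Let $\X$ be a finite family of such fields. Denote by $D_y\X$ the space of vectors
that belong to $\spn\{Y(y),v_{YZ}:Y,Z\in\X\}$ for every choice of
$v_{YZ}\in[Y,Z](y)$. For $C^1$-smooth fields, $D_y\X$ is the span of the fields and
their first commutators at $y$.

\begin{theorem} \label{Th:Chow}
Let $\X_1\subset\dots\subset\X_r$ be finite families of locally Lipschitz vector
fields on a connected smooth manifold $\M$. Suppose that at every point $y$
$$
 Z(y)\in D_y\X_i\quad\text{for all }Z\in\X_{i+1},\ i<r,\qquad\text{and}\qquad
 D_y\X_r=T_y\M .
$$
Then any two points can be joined by finitely many segments of integral lines of
the fields of $\X_1$. The number of segments is bounded for points in a compact
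set.
\end{theorem}

Theorem~\ref{Th:BV} is obtained locally by taking for $\X_i$ the basic fields of
degree at most $i$. We do not claim the estimates of the lengths of the segments
that \cite{BV} gives in the equiregular $C^1$ case.

\begin{proof}
Let $S$ be a nonempty plaque of an orbit of $\X_1$. After shrinking it, we may
assume that $S$ is closed in an open subset $\Omega$ of a chart. Say that a field
\emph{preserves} $S$ if every integral line in $\Omega$ that meets $S$ lies in $S$.
The fields of $\X_1$ preserve $S$.

A vector $\nu\neq0$ is an \emph{exterior normal} at $y\in S$ if the open ball with
center $y+\nu$ and radius $|\nu|$ lies in $\Omega\setminus S$. In that case
\begin{equation} \label{Eq:Normal}
 2\langle\nu,z-y\rangle\le|z-y|^2\qquad\text{for all }z\in S .
\end{equation}
Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo} states that a locally Lipschitz field
orthogonal to all exterior normals of a relatively closed set preserves that set.

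Suppose that all the fields of $\X_i$ preserve $S$, and let $\nu$ be an exterior
normal at $y$. Let $Y,Z\in\X_i$. Applying \eqref{Eq:Normal} to $z=\exp(\pm sY)(y)$
gives $\langle\nu,Y(y)\rangle=0$. Applying it to $z=\gamma(s)$ and using
\eqref{Eq:Comm}, we find $v\in[Y,Z](y)$ with $\langle\nu,v\rangle\le0$. Exchanging
$Y$ and $Z$ gives $v'\in[Y,Z](y)$ with $\langle\nu,v'\rangle\ge0$. By convexity, some
$v_{YZ}\in[Y,Z](y)$ is orthogonal to $\nu$. Hence $\nu$ is orthogonal to $D_y\X_i$.
If $i<r$, Bony's theorem shows that the fields of $\X_{i+1}$ preserve $S$.

By induction, every exterior normal is orthogonal to $D_y\X_r=T_y\M$. So $S$ has no
exterior normals. If $S$ had a boundary point in $\Omega$, we could take a nearby
point outside $S$, and its nearest point in $S$ would carry an exterior normal.
Therefore $S$ is open in $\M$.

Thus all orbits are open, and the connected manifold $\M$ is a single orbit. The
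bound on the number of segments follows from item~3) of Theorem~\ref{Th:Main} by
compactness.
\end{proof}

Without plaques this argument applies only to the closure of an orbit, and it shows
only that the orbit is dense.

\subsection{Accessibility of partially hyperbolic diffeomorphisms}

A $C^1$-diffeomorphism $f$ of a closed manifold $\M$ is \emph{partially hyperbolic}
if there are a continuous invariant splitting $T\M=E^s\oplus E^c\oplus E^u$ and a
Riemannian metric such that
$$
 |Df\,v^s|<|Df\,v^c|<|Df\,v^u|,\qquad |Df\,v^s|<1<|Df\,v^u|
$$
for all unit vectors $v^s,v^c,v^u$ of these bundles at the same point. This
condition is $C^1$-open. The bundles $E^s$ and $E^u$ are tangent to the stable and
unstable foliations, which are continuous foliations with $C^1$ leaves. Their local
leaves depend continuously, in the $C^1$ topology, on the point and on $f$
\cite{HPS}. The \emph{accessibility class} of a point is the set of points joined to
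it by finitely many paths, each lying in a stable or an unstable leaf.

\begin{lemma} \label{L:Flows}
There are finitely many flows $\varphi^j_g$ on $\M$, defined for all $g$ in a
$C^1$-neighborhood of $f$, with the following properties. Their trajectories lie in
stable or unstable leaves of $g$. The orbits of the family $\{\varphi^j_f\}$ are the
accessibility classes of $f$. Finally, $\varphi^j_g\to\varphi^j_f$ uniformly on
$[-1,1]\times\M$ as $g\to f$.
\end{lemma}

\begin{proof}
Near a given point choose smooth coordinates $(a,b)$ in which $E^s$ at that point
is the $a$-plane. Let $Q$ be a small open box around the origin, and let $g$ be
close to $f$. For $(a,b)\in Q$, the local stable leaf of $g$ through $(0,b)$ is the
graph of a function $a\mapsto\gamma_g(a,b)$, and $\gamma_g(a,b)$ is continuous in
$(g,a,b)$. Distinct graphs are disjoint. So $h_g(a,b)=(a,\gamma_g(a,b))$ is an open
embedding of $Q$, by invariance of domain.

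Choose $\chi\in C_c^\infty(Q)$ with $\chi(0)=1$. Let $\psi$ be the flow of one of the
fields $\chi\,\partial/\partial a_i$. Put
$\varphi_{g,s}=h_g\circ\psi_s\circ h_g^{-1}$ on $h_g(Q)$, and extend it by the
identity. This is a flow along the stable leaves of $g$.

To prove convergence, take a compact box $Q_1\subset Q$ containing
$\operatorname{supp}\chi$ in its interior. For $g$ close to $f$ we have
$h_g(Q_1)\supset h_f(\operatorname{supp}\chi)$, by stability of the degree. So both
$\varphi_g$ and $\varphi_f$ are stationary outside $h_g(Q_1)$. Let $y=h_g(z)$ with
$z\in Q_1$. The point $\varphi_{g,s}(y)=h_g(\psi_sz)$ is uniformly close to
$h_f(\psi_sz)=\varphi_{f,s}(h_fz)$, and the latter is uniformly close to
$\varphi_{f,s}(y)$.

Finitely many sets of the form $h_f(\{\chi\ne0\})$ cover $\M$. The corresponding
flows $\varphi_f$ act locally transitively on every stable leaf, and hence
transitively. Repeat the construction for the unstable foliation.
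\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Access}]
If $f$ is accessible, then the flows $\varphi^j_f$ of Lemma~\ref{L:Flows} have a
single orbit. By Corollary~\ref{C:Stable}, so do the flows $\varphi^j_g$ for all $g$
that are $C^1$-close to $f$. Their orbits are contained in accessibility classes of
$g$. Hence $g$ is accessible.
\end{proof}

The diffeomorphism $f$ is \emph{dynamically coherent} if there are invariant
foliations tangent to $E^c\oplus E^s$ and to $E^c\oplus E^u$. Their leaves intersect
in the center leaves, and they are subfoliated by the stable and the unstable
leaves respectively. Sliding along stable or unstable leaves inside them defines
local \emph{holonomies} between center leaves. These are $C^1$-diffeomorphisms if,
for instance, $f$ is $C^2$-smooth and center bunched \cite{PSW}.

\begin{theorem} \label{Th:Classes}
Every accessibility class of a partially hyperbolic diffeomorphism is, in the orbit
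topology, a rational homology manifold covered by plaques. Suppose in addition that
$f$ is dynamically coherent.

$1)$ If $\dim E^c\le3$, then every class is a topological manifold.

$2)$ If the holonomies are $C^1$-diffeomorphisms, then every class is a topological
manifold, and its plaques meet the local center leaves in $C^1$-submanifolds.
\end{theorem}

\begin{proof}
The first assertion follows from Lemma~\ref{L:Flows} and Theorem~\ref{Th:Main}.

Let $f$ be coherent. Let $S$ be a plaque of a class $\Or$, closed in an open set
$\Omega$, and let $y\in S$. The set $S$ contains every connected open piece of a
stable or unstable leaf that lies in $\Omega$ and meets $S$. Take a small disk $D$
around $y$ in the center leaf. The local stable leaves through $D$ fill a disk in
the center-stable leaf, and the local unstable leaves through that disk fill a
neighborhood of $y$ in $\M$. This identifies the neighborhood with
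$D\times\R^{m}$, where $m=\dim E^s+\dim E^u$. Under this identification $S$ becomes
$Y\times\R^m$, where $Y=S\cap D$. So $Y$ is a locally closed subset of $D$ and a
rational homology manifold of dimension $n-m$.

If $\dim E^c\le3$, then either $n=N$ or $n-m\le2$. In both cases $\Or$ is a
topological manifold. This proves 1).

Two plaques through a point coincide near that point. So the germ of $Y$ at $y$
depends only on $y\in\Or$. The holonomy along a short stable or unstable path inside
a plaque takes the germ at one end to the germ at the other. Any two points of
$\Or$ are joined by finitely many such short paths. Under the hypothesis of 2), the
germs of $Y$ at any two of its points are therefore equivalent under a local
$C^1$-diffeomorphism of $D$. By the theorem of Repov\v s, Skopenkov and \v S\v cepin
\cite{RSS}, a locally compact subset of a Euclidean space with this property is a
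$C^1$-submanifold. This proves 2).
\end{proof}

\end{document}
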